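\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{microtype,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sphere}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathscr C}
\newcommand{\LL}{\mathscr L}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\FF}{\mathscr F}
\newcommand{\Ro}{\mathring R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{Complete Einstein Metrics from the Ricci Flow}
\author{Claude}
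\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every Ricci flow of bounded geometry on a compact time
interval is a limit of complete Einstein manifolds. If the flow lives on
$M$, then for all large $N$ the product $M\times\RR^{N+1}$ has a complete
Einstein metric whose rescaled slices reproduce the flow up to $O(1/N)$.
The same construction corrects Perelman's almost Ricci-flat metric to an
exactly Ricci-flat one. It follows that every $n$-manifold, multiplied by
a Euclidean space whose dimension depends only on $n$, has a complete
Einstein metric. It also follows that every closed Riemannian manifold,
multiplied by a small round sphere of such a dimension, is the conformal
infinity of a Poincar\'e--Einstein metric. The gauged Einstein equation
is elliptic for finite $N$ and degenerates to a parabolic equation as
$N\to\infty$. We solve it using an inverse estimate whose loss is
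polynomial in the dimension.
\end{abstract}

\section{Introduction and main result}

The Ricci flow behaves in many respects like the Einstein equation in
infinitely many dimensions. Perelman \cite[\S6]{Perelman} attached to a
flow on $M^n$ a metric in dimension $n+N+1$ whose Ricci tensor vanishes
modulo $1/N$. A formal use of the Bishop--Gromov inequality on this space
leads to his reduced volume. Related space-time constructions, which
solve a soliton equation in a degenerate or an approximate sense, are due
to Chow and Chu \cite{ChowChu} and to Cabezas-Rivas and Topping
\cite{CRT}. These works leave an existence problem open: does a given
Ricci flow come from genuine Einstein metrics? A small Ricci tensor does
not by itself produce a nearby solution, since the dimension grows as the
error decreases. Continuation from one slice is an ill-posed Cauchy
problem. We prove that the Einstein metrics exist, and that with a
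negative Einstein constant they can be taken complete.

Let $M$ be an $n$-manifold without boundary, possibly noncompact or
disconnected. A metric has \emph{bounded geometry} if it is complete, its
injectivity radius is positive, and its curvature tensor is bounded
together with each covariant derivative. A solution of
$\partial_tg=-2\Ric(g)$ on $[0,T]$ has bounded geometry if these bounds
are uniform in $t$. This is automatic when $M$ is closed. Write
$X=M\times\RR^{N+1}$, let $r=|y|$ for $y\in\RR^{N+1}$, and let
$g_\Sphere$ be the unit metric on $\Sphere^N$. With $\tau=r^2/2$,
Perelman's metric is
\begin{equation}\label{eq:perelman}
 G^{\mathrm P}_N=g(T-\tau)+\Bigl(\frac N{2\tau}+R\Bigr)d\tau^2
 +2N\tau\,g_\Sphere ,
\end{equation}
where $R$ is the scalar curvature of $g(T-\tau)$. Its complete
counterpart on $X$ is
\begin{equation}\label{eq:model}
 G^0_N=Wg(t)+N\Bigl(\frac{dr^2}{W}+r^2g_\Sphere\Bigr),\qquad
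 W=1+\frac{r^2}{2T},\qquad t=\frac TW .
\end{equation}

Two classical existence problems are connected with this one. The first
asks which manifolds have complete Einstein metrics; see the introduction
of \cite{Besse}. The second is the filling problem. An Einstein metric
$G$ on the interior of a compact manifold with boundary is
\emph{Poincar\'e--Einstein} if $x^2G$ extends to a $C^{2,\alpha}$ metric
for a boundary defining function $x$. The induced conformal class on the
boundary is its \emph{conformal infinity}, and one asks which classes
occur. Graham and Lee \cite{GrahamLee} filled the classes near the round
sphere. Biquard \cite{Biquard} and Lee \cite{Lee} treated perturbations
of any nondegenerate solution, Mazzeo and Pacard \cite{MP} formed
boundary connected sums, and Anderson \cite{Anderson} developed a degree
theory in dimension four. Other complete examples come from ordinary
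differential equations \cite{Bohm} and from K\"ahler geometry
\cite{ChengYau}. For an arbitrary conformal class, Gursky and
Sz\'ekelyhidi \cite{GS} solved the equation in a collar of the boundary,
while Gursky and Han \cite{GH} found classes on $\Sphere^7$ with no
filling on the ball. We know of no earlier global existence theorem in
which a factor of the boundary has arbitrary dimension, topology and
metric.

\begin{theorem}\label{thm:main}
Let $g(t)$, $0\le t\le T$, be a Ricci flow of bounded geometry on $M$.
There are constants $N_0$, $C$ and $c>0$ such that, for every $N\ge N_0$,
the manifold $X$ has a smooth $O(N+1)$-invariant metric $G_N$ with the
following properties.
\begin{enumerate}[label=\textup{(E\arabic*)},leftmargin=*]
\item $G_N$ is complete and $\Ric(G_N)=-(2T)^{-1}G_N$.
\item $(1-C/N)G_N^0\le G_N\le(1+C/N)G_N^0$. For every $y$, with $W$ and
$t$ as in \eqref{eq:model},
\[
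 \bigl\|W^{-1}G_N|_{M\times\{y\}}-g(t)\bigr\|_{C^2(M,g(0))}\le C/N .
\]
\item Over each closed component of $M$, the metric $G_N$ is
Poincar\'e--Einstein with conformal infinity
$[g(0)+2NT\,g_\Sphere]$.
\item $G_N$ is strictly stable: every compactly supported symmetric
two-tensor $h$ satisfies
$\int(|\nabla h|^2-2\ip{\Ro h}{h})\ge c\int|h|^2$.
\end{enumerate}
Furthermore, let $0<\tau_1<T$. After $N_0$ and $C$ are increased in terms
of $\tau_1$, the set $\{\tau<\tau_1\}\subset X$ has a smooth invariant
metric $\widetilde G_N$ such that
\begin{equation}\label{eq:flat}
 \Ric(\widetilde G_N)=0,\qquad
 \pm\bigl(\widetilde G_N-G_N^{\mathrm P}\bigr)
 \le C\bigl(N^{-1}g(0)+N^{-2}G_N^{\mathrm P}\bigr).
\end{equation}
\end{theorem}

No smallness, symmetry or curvature sign is assumed. The error in
\eqref{eq:flat} is small enough to detect the term $R\,d\tau^2$ of
\eqref{eq:perelman}. Since the initial metric of a Ricci flow is
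arbitrary, the theorem solves both classical problems after
stabilization.

\begin{corollary}\label{cor:stable}
For each $n$ there is an integer $N(n)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For every $n$-manifold $M$ and every $N\ge N(n)$, the manifold
$M\times\RR^{N+1}$ has a complete Einstein metric.
\item If $(M^n,g_0)$ is closed and $N\ge N(n)$, then for all sufficiently
small $s>0$ the class $[g_0+s^2g_\Sphere]$ is the conformal infinity of a
strictly stable Poincar\'e--Einstein metric on $M\times\RR^{N+1}$.
\end{enumerate}
If a closed manifold $M$ has a metric of negative sectional curvature,
then for all sufficiently large $N$, depending on $M$, there is a
Poincar\'e--Einstein metric of negative sectional curvature on
$M\times\RR^{N+1}$.
\end{corollary}

Thus the homotopy type and the stable tangent bundle alone never obstruct
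a complete Einstein metric. Every vector bundle of rank greater than
$d+N(2d)$ over a $d$-manifold has one, because such a bundle is the sum
of a bundle of rank $d$ and a trivial bundle. Every finitely presented
group is the fundamental group of a Poincar\'e--Einstein manifold of the
fixed dimension $N(4)+5$. The last assertion of the corollary is an
Einstein counterpart, for trivial bundles of high rank, of Anderson's
theorem on negatively curved vector bundles \cite{Anderson87}. We do not
solve the unstabilized problems, we do not compute $N(n)$, and we do not
treat flows past a singular time.

The method comes from the paper of Wang and Yang \cite{WY} on a
gradient-weighted Hessian equation. There a small parameter multiplies
the second derivative in a radial variable, and the limiting equation is
an inverse curvature flow. They cancel the error to high order with
parabolic correctors, bound the inverse of the linearization by a fixed
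negative power of the parameter, and finish by contraction. We follow
this scheme with $\eps=1/N$. Three further points arise. The equation is
a system with constraints and a gauge. The dimension tends to infinity
with the parameter, so the Schauder constants must be controlled in terms
of it. Finally, the Ricci-flat problem has a boundary. We remove the
boundary by letting the Einstein constant depend on the radius of the
sphere, in a way that preserves the Bianchi identity.

The use of the maximum principle for the linearized Einstein equation
goes back to \cite{GrahamLee}, and the gauge to DeTurck \cite{DeTurck}
and Biquard \cite{Biquard}. For mean curvature flow, approximation by
exact elliptic solutions is Ilmanen's elliptic regularization
\cite{Ilmanen}. Scalar parabolic equations appear as high-dimensional
limits of elliptic ones in the work of Davey \cite{Davey} and de Dios
Pont \cite{dDP}. Formal relations between Einstein metrics and the Ricci
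flow were also found by Emparan and Suzuki \cite{ES} and by Khaitan
\cite{Khaitan}.

Section~\ref{sec:prelim} introduces the modified Einstein equation and
computes it for metrics close to the flow. Section~\ref{sec:inverse}
contains the inverse estimate. The gauged equation is solved in
Section~\ref{sec:perturb}. In Section~\ref{sec:proof} we remove the gauge
and prove the theorem and its corollary.

\section{Preliminaries}\label{sec:prelim}

\subsection{Warped products and a modified Einstein equation}

This subsection sets up one equation that covers both parts of
Theorem~\ref{thm:main}.

For a metric $G$ put $\beta_Gh=-\Div h+\frac12d\tr h$ and
$\delta_G^*V=\frac12\mathcal L_{V^\sharp}G$. The Lichnerowicz Laplacian
is $\Delta_Lh=\nabla^*\nabla h-2\Ro h+\Ric\circ h+h\circ\Ric$, where
$\Ro G=\Ric$. On functions, $\Delta=-\nabla^*\nabla$. We use the standard
identities \cite[Ch.~1]{Besse}
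\begin{equation}\label{eq:standard}
 \beta_G\Ric(G)=0,\qquad
 D\Ric_G(h)=\tfrac12\Delta_Lh-\delta_G^*\beta_Gh,\qquad
 2\beta_G\delta_G^*V=\nabla^*\nabla V-\Ric(V).
\end{equation}

A \emph{profile} is a smooth positive function $W(r)$ on $[0,\infty)$
such that $\mu_0=(1-W)/r^2$ is constant near $r=0$ and equals a negative
constant $-\kappa$ for large $r$. With $\eps=1/N$, set
\begin{equation}\label{eq:lambdamu}
 \lambda=-\frac{W'}{2r}=\mu_0+\frac r2\mu_0',\qquad
 \mu=\mu_0-\eps(n-1)(\lambda-\mu_0).
\end{equation}
On any interval where $\mu_0$ is constant, $\lambda=\mu=\mu_0$.

Let $N\ge2$. Away from the axis $r=0$, an $O(N+1)$-invariant metric on
$X$ has the form $G=\bar G+G_F$. Here $\bar G$ is a metric on the base
$B=M\times(0,\infty)$, and $G_F=\varphi^2g_\Sphere$ on the fibre
$F=\Sphere^N$, with $\varphi$ a function on $B$. Define
\[
 r_G=\varphi/\sqrt N,\qquad
 S(G)=\lambda(r_G)\,\bar G+\mu(r_G)\,G_F .
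\]
Near the axis $S(G)$ is a constant multiple of $G$, so it extends
smoothly. We shall solve
\begin{equation}\label{eq:modified}
 \Ric(G)=S(G).
\end{equation}

\begin{lemma}[Warped products]\label{lem:warped}
Let $G$ be invariant and put $A=-\varphi^{-1}\bar\nabla^2\varphi$. The
curvature operator preserves $\Lambda^2TB$, $TB\otimes TF$ and
$\Lambda^2TF$. On these spaces it equals, respectively, the curvature
operator $\bar R$ of $\bar G$, the map $A\otimes\mathrm{Id}$, and the
scalar $(1-|d\varphi|^2)/\varphi^2$. An invariant tensor
$E=\bar E+bG_F$ satisfies
\begin{equation}\label{eq:warpedbianchi}
 -\beta_GE=\Div_{\bar G}\bar E
 +\frac N\varphi\bigl(\bar E(\bar\nabla\varphi,\cdot)-b\,d\varphi\bigr)
 -\frac12d\bigl(\tr\bar E+Nb\bigr).
\end{equation}
In particular, $\beta_GS(G)=0$ for every invariant metric $G$.
\end{lemma}

\begin{proof}
The curvature and divergence formulas are the usual ones for a warped
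product; see \cite[Ch.~9]{Besse}. They give
\[
 -\beta_GS(G)=\Bigl(\frac{N(\lambda-\mu)}r
 -\frac{(n-1)\lambda'+N\mu'}2\Bigr)\Big|_{r=r_G}\,dr_G .
\]
By \eqref{eq:lambdamu}, each of the two fractions equals
$(N+n-1)\mu_0'/2$.
\end{proof}

\subsection{The reference flow and the radial equations}

We now turn the radius into the time of the flow and compute every
component of \eqref{eq:modified}.

Fix a profile and a Ricci flow $g$ of bounded geometry on $[0,T]$, where
\[
 T=\int_0^\infty\frac{u\,du}{W(u)^2}.
 \qquad\text{Set}\qquad t=\int_r^\infty\frac{u\,du}{W(u)^2}.
\]
The axis is $t=T$, and $r^2$ is a smooth coordinate on $[0,T]$ there.
Infinity is $t=0$, and near it $t=1/(2\kappa W)$. Hence $W^{-1}$,
$\lambda$, $\mu_0$, $tW$ and $q=r^2/W$ are smooth functions of
$t\in[0,T]$, and $tW$ is positive. The derivation
\[
 \Theta=r\partial_r=-qW^{-1}\partial_t
\]
is a smooth multiple of $t\partial_t$, with factor $-2$ at $t=0$.

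Let $\CC$ be the space of smooth tensor fields on $M$, depending on
$(t,\eps)\in[0,T]\times[0,\eps_0]$, for which every derivative in $t$,
$\eps$ and along $M$ is bounded with respect to $g(0)$. The number
$\eps_0>0$ may be decreased finitely many times. An element of $\CC$ that
vanishes to order $i$ at $\eps=0$ and to order $j$ at $t=0$ lies in
$\eps^it^j\CC$. This subspace is preserved by $\Theta$ and by derivatives
along $M$.

\begin{proposition}[Linearized flow]\label{prop:flow}
For each symmetric two-tensor $f\in\CC$ there is $h\in\CC$ with
$\partial_th+2D\Ric_g(h)=f$ and $h|_{t=0}=0$.
\end{proposition}

\begin{proof}
Solve $\partial_th_1+\Delta_Lh_1=f$ with zero initial value. This system
is strictly parabolic with scalar principal part. By bounded geometry,
the maximum principle and local parabolic estimates give a solution in
$\CC$. Define a vector field $Y\in\CC$ by
$\partial_tY=(\beta_gh_1)^\sharp$ and $Y|_{t=0}=0$. Naturality of the
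Ricci tensor gives
$(\partial_t+2D\Ric_g)\mathcal L_Yg=\mathcal L_{\partial_tY}g
=2\delta_g^*\beta_gh_1$. By \eqref{eq:standard},
$h=h_1+\mathcal L_Yg$ is the required solution.
\end{proof}

Call a pair $(\gamma,m)$, consisting of a symmetric two-tensor and a
function, \emph{admissible} if $\gamma-g$ and $m-\mu_0$ lie in $\eps\CC$.
It determines the metric
\begin{equation}\label{eq:ansatz}
 G_*=W\gamma+N\Bigl(\frac{dr^2}w+r^2g_\Sphere\Bigr)
 =W\gamma+N|dy|^2+\frac{Nm}w\,(y\cdot dy)^2,\qquad w=1-r^2m .
\end{equation}
The following quantities belong to $\CC$:
\[
 v=\frac wW=1-q(m-\mu_0),\qquad
 p=\frac{\partial_r(W\gamma)}{2r}=-\lambda\gamma-\frac{\partial_t\gamma}{2W},
 \qquad
 \widetilde m=-\frac{\partial_rw}{2r}=m+\frac12\Theta m .
\]
Since $v=1+O(\eps)$, the metric $G_*$ is smooth and complete on $X$ for
large $N$. In the rest of this section, traces, products, divergences and
Hessians of tensors on $M$ are taken with $\gamma$. Let
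$\nu=\sqrt{\eps w}\,\partial_r$ be the unit normal of the slices, and let
$k$ be their second fundamental form in $B$.

\begin{lemma}[Radial equations]\label{lem:radial}
For the metric $G_*$ one has $k=W\sqrt{\eps qv}\,p$ and
\begin{equation}\label{eq:A}
 A|_{TM}=-\eps Wvp,\quad A(\nu,\nu)=\eps\widetilde m,\quad
 A(\nu,\cdot)|_{TM}=\tfrac12\sqrt{\eps q/v}\,dm,\quad
 \frac{1-|d\varphi|^2}{\varphi^2}=\eps m .
\end{equation}
The radial curvature of the base is
$\bar R(\cdot,\nu,\nu,\cdot)=W\Pi$, where
\begin{equation}\label{eq:Pi}
 \Pi=-W^{-1}v^{1/2}\nabla^2v^{-1/2}
 -\eps\bigl(v(p+\Theta p)-q\widetilde mp-qvp^2\bigr).
\end{equation}
The error $E=\Ric(G_*)-S(G_*)$ has components $E|_{TM}=Wa$,
$E|_{TF}=bG_F$, $E(\nu,\nu)=e$ and $E(\nu,\cdot)|_{TM}=\sqrt{Nq}\,z$,
where
\begin{equation}\label{eq:errors}
\begin{aligned}
 a&=W^{-1}\Ric(\gamma)-vp-\lambda\gamma+\Pi
     -\eps qv\bigl((\tr p)p-p^2\bigr),\\
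 b&=m-\mu+\eps\bigl(\tfrac12\Theta m-v\tr p\bigr),\\
 e&=\widetilde m-\lambda+\tr\Pi,\\
 z&=\tfrac12v^{-1/2}dm+\eps(\Div-d\tr)(v^{1/2}p).
\end{aligned}
\end{equation}
All four lie in $\eps\CC$. At $t=0$,
\begin{equation}\label{eq:infinity}
 a=b\gamma,\qquad b=\kappa+(1+n\eps)m .
\end{equation}
\end{lemma}

\begin{proof}
The base metric is $\ell^2dr^2+W\gamma$ with $\ell=(\eps w)^{-1/2}$.
Thus $k=\partial_r(W\gamma)/(2\ell)=\sqrt{\eps w}\,rp$, as stated. The
warping function is $\varphi=r/\sqrt\eps$, so $\nu\varphi=\sqrt w$. The
tangential, normal and mixed parts of $\bar\nabla^2\varphi$ are
$\sqrt w\,k$, $\nu\sqrt w$ and $d\sqrt w$. This gives \eqref{eq:A}. The
Riccati equation reads
\[
 \bar R(\cdot,\nu,\nu,\cdot)
 =-\ell^{-1}\nabla^2\ell-\ell^{-1}\partial_rk+W^{-1}k^2,
\]
and $\ell^{-1}\partial_rk=\eps W(v(p+\Theta p)-q\widetilde mp)$. This
proves \eqref{eq:Pi}. The Gauss and Codazzi equations give
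\[
\begin{aligned}
 \Ric(\bar G)|_{TM}&=\Ric(\gamma)+W\Pi-W^{-1}\bigl((\tr k)k-k^2\bigr),\\
 \Ric(\bar G)(\nu,\cdot)|_{TM}&=W^{-1}(\Div-d\tr)k .
\end{aligned}
\]
By Lemma~\ref{lem:warped}, $\Ric(G_*)$ equals $\Ric(\bar G)+NA$ on $TB$
and $(\tr_{\bar G}A+(N-1)\eps m)G_F$ on $TF$. Substitution gives
\eqref{eq:errors}.

If $\eps=0$ and $m=\mu_0$, then $v=1$, $\widetilde m=\lambda$ and
$\Pi=0$. For any $\gamma$ the formulas then reduce to
\begin{equation}\label{eq:limit}
 a=W^{-1}\bigl(\Ric(\gamma)+\tfrac12\partial_t\gamma\bigr),\qquad
 b=e=0,\qquad z=0 .
\end{equation}
These vanish for $\gamma=g$. Finally, at $t=0$ we have $W^{-1}=0$,
$q=1/\kappa$, $\lambda=\mu=-\kappa$, $p=\kappa\gamma$ and
$\widetilde m=m=-\kappa v$. Hence $\Pi=-\eps\kappa v\gamma$,
$b=\kappa(1-v-n\eps v)$ and $a=b\gamma$.
\end{proof}

The second time derivative of $\gamma$ enters $a$ only through
$\eps v\Theta p$. By \eqref{eq:limit}, the equations $a=b=0$ are
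therefore a singular perturbation of the Ricci flow. The other two
components are controlled by them.

\begin{lemma}[Constraints]\label{lem:constraints}
If $a,b\in\eps^Kt^2\CC$, then $e,z\in\eps^Kt^2\CC$.
\end{lemma}

\begin{proof}
By \eqref{eq:standard} and Lemma~\ref{lem:warped}, $\beta_{G_*}E=0$.
Write $\zeta=\sqrt{Nq}\,z$. Since $d\log\ell=-\frac12d\log v$ along $M$,
the base divergence has components
\[
\begin{aligned}
 (\Div_{\bar G}\bar E)(\nu)&=\nu e+\sqrt{\eps qv}\,(e\tr p-\ip pa)
 +W^{-1}(\Div\zeta-\ip\zeta{d\log v}),\\
 (\Div_{\bar G}\bar E)|_{TM}&=\ell^{-1}\partial_r\zeta
 +\sqrt{\eps qv}\,(\tr p)\zeta+\Div a
 -\tfrac12a(\nabla\log v,\cdot)+\tfrac12e\,d\log v .
\end{aligned}
\]
Insert these in \eqref{eq:warpedbianchi}, using
$\nu=\sqrt{\eps v/q}\,\Theta$, $N\nu\varphi/\varphi=\sqrt{Nv/q}$ and
$\Theta\sqrt q=(1+\lambda q)\sqrt q$. Multiply the normal part by
$\sqrt{\eps q/v}$ and the tangential part by $\eps/\sqrt v$. The result
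is
\begin{gather}
\begin{multlined}[b]
 (1+\eps q\tr p)e+\frac\eps2\Theta e
 +\frac q{W\sqrt v}\bigl(\Div z-\ip z{d\log v}\bigr)\\
 =b+\frac12\Theta b+\eps q\ip pa+\frac\eps2\Theta\tr a,
\end{multlined}\label{eq:B1}\\
\begin{multlined}[b]
 \bigl(1+\eps(1+\lambda q+q\tr p)\bigr)z+\eps\Theta z
 +\frac\eps{2\sqrt v}(e\,d\log v-de)\\
 =\frac1{2\sqrt v}\Bigl(db+\eps\bigl(d\tr a-2\Div a
 +a(\nabla\log v,\cdot)\bigr)\Bigr).
\end{multlined}\label{eq:B2}
\end{gather}
For fixed $(\gamma,m)$ these identities are polynomial in $\eps$, so they
hold for all $\eps$ and not only for $\eps=1/N$. Both right-hand sides
lie in $\eps^Kt^2\CC$.

If $e,z\in\eps^j\CC$ with $j<K$, then \eqref{eq:B2} gives
$z\in\eps^{j+1}\CC$, and \eqref{eq:B1} then gives $e\in\eps^{j+1}\CC$.
Hence $e,z\in\eps^K\CC$. Next suppose $e,z\in t^j\CC$ with
$j\in\{0,1\}$, and let $e_j,z_j$ be the Taylor coefficients of $t^j$.
Because $W^{-1}\in t\CC$, equation \eqref{eq:B1} gives
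$(1+(n-j)\eps)e_j=0$. Then \eqref{eq:B2} gives $(1+(n-2j)\eps)z_j=0$.
Thus $e,z\in t^2\CC$.
\end{proof}

\section{An inverse estimate with polynomial loss}\label{sec:inverse}

The aim of this section is to invert the gauged linearization of
\eqref{eq:modified}, with norm at most a fixed power of $N$. Fix an
admissible pair and its metric $G_*$. For a small invariant tensor $h$
set
\begin{equation}\label{eq:gauged}
 \FF(h)=\Ric(G)-S(G)+\delta_G^*\beta_{G_*}h,\qquad G=G_*+h .
\end{equation}
Let $h_B$ and $h_F$ be the base and fibre blocks of $h$. Then
$r_G=r(1+\eps\tr h_F)^{1/2}$. By \eqref{eq:standard}, the derivative of
$\FF$ at zero is $\LL=\frac12\nabla^*\nabla+\ZZ$, where
\begin{equation}\label{eq:Z}
 \ZZ h=-\Ro h+\tfrac12(E\circ h+h\circ E)
 -\tfrac12\eps r(\tr h_F)\bigl(\lambda'\bar G+\mu'G_F\bigr).
\end{equation}
All quantities here refer to $G_*$. The last term is supported where $r$
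lies in a compact subset of $(0,\infty)$. We use \eqref{eq:Z} to define
$\LL$ on all symmetric two-tensors.

\begin{lemma}[Curvature and weight]\label{lem:weight}
There are positive constants $C_1,\Lambda,c_1$, independent of $N$, such
that $\psi=C_1(t+\sqrt\eps)$ and $\rho=t^2e^{\Lambda t}$ satisfy, for all
large $N$ and all $h$,
\begin{equation}\label{eq:weight}
 -2\ip{\ZZ h}h\le\psi|h|^2,\qquad \Ric(G_*)\le\psi G_*,\qquad
 \Delta\rho\le-(\psi+c_1)\rho .
\end{equation}
\end{lemma}

\begin{proof}
Take an orthonormal frame $e_1,\ldots,e_N$ of the fibre, and let $h_i$ be
the base component of $h(e_i,\cdot)$. Lemma~\ref{lem:warped} and
\eqref{eq:A} give
\[
 \ip{\Ro h}h=\ip{\Ro_{\bar G}h_B}{h_B}+2\ip A{h_B}\tr h_F
 -2\sum_iA(h_i,h_i)+\eps m\bigl((\tr h_F)^2-|h_F|^2\bigr).
\]
The base has fixed dimension. The Gauss and Codazzi equations and
\eqref{eq:Pi} bound its curvature by $C(W^{-1}+\sqrt\eps)$. Since
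$dm=O(\eps)$, we have $|A|\le C\eps$. Also
$(\tr h_F)^2\le N|h_F|^2$. Finally $m\le C(t+\eps)$, because $\mu_0$ is
bounded and is negative near $t=0$. Therefore
$\ip{\Ro h}h\le C(t+\sqrt\eps)|h|^2$.

By Lemma~\ref{lem:radial}, the operator norm of $E$ is $O(\sqrt\eps)$.
The last term of \eqref{eq:Z} has norm at most
$C\eps\sqrt N\,|h|\sqrt N=C|h|$, and $t$ is bounded below on its support.
This proves the first inequality. The second follows from
$\Ric(G_*)=S(G_*)+E$ and $\lambda,\mu\le Ct$.

Put $\mathcal D=-W^{-1}\partial_t$, so that $\Theta=q\mathcal D$. A
function $f$ of $r$ alone satisfies
$\nu f=\sqrt{\eps qv}\,\mathcal Df$, and hence
\[
 \Delta f=\nu(\nu f)+\bigl(\sqrt{\eps qv}\tr p+\sqrt{Nv/q}\bigr)\nu f
 =v\mathcal Df+\eps\bigl(v\Theta\mathcal Df+c_*\mathcal Df\bigr)
\]
for some $c_*\in\CC$. It follows that
\[
 \frac{\Delta\rho}\rho=-\frac{2+\Lambda t}{tW}+O(\eps),
\]
where the error depends on $\Lambda$. With $C_0=\max tW$, choose
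$\Lambda=C_0C_1$ and $c_1=1/C_0$, and then take $N$ large.
\end{proof}

We measure regularity in the following charts. At a point
$(x_0,y_0)\in X$, let $\xi$ be normal coordinates for $g(0)$ centred at
$x_0$, and put $r_0=|y_0|$. Use the coordinates
\[
 \bigl(\xi,\sqrt N(y-y_0)\bigr)\quad\text{if }r_0\le2,\qquad
 \bigl(r_0\xi,\ \sqrt N\log(r/r_0),\ \sqrt N\,r_0\vartheta\bigr)
 \quad\text{if }r_0>2,
\]
where $\vartheta$ denotes stereographic coordinates centred at $y_0/r_0$.
Restrict each chart to a Euclidean ball of a small radius $2\iota$ that
does not depend on $N$. By \eqref{eq:ansatz}, on these balls $G_*$ is
uniformly equivalent to the Euclidean metric, and $\rho$ varies by a
bounded factor. The components of $G_*$ and of the transition maps, with
their derivatives up to order five, are bounded by a power of $N$.

Fix $\alpha=1/2$. Let $\|h\|_{j,\alpha}$ be the supremum, over all centres
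and all components of $h$, of the $C^{j,\alpha}$ norm on the ball of
radius $\iota$ divided by the value of $\rho$ at the centre. Define
$\|h\|_j$ in the same way using $C^j$.

From now on $N^C$ denotes a power of $N$ with an \emph{absolute}
exponent, and estimates are asserted for $N$ beyond a threshold that may
depend on the admissible pair. Any constant depending on that pair is
then absorbed by one factor of $N$. Summing over a bounded number of
tensor indices costs a factor $N^C$. So does a change of chart, and hence
so does replacing $\iota$ by $2\iota$ in the norms.

\begin{lemma}[Inverse estimate]\label{lem:inverse}
For all large $N$ and every $f$ with $\|f\|_{0,\alpha}<\infty$, there is a
unique solution of $\LL h=f$ with $\|h\|_{2,\alpha}<\infty$. It satisfies
\[
 \|h\|_{2,\alpha}\le N^C\|f\|_{0,\alpha},
\]
and it is invariant if $f$ is invariant.
\end{lemma}

\begin{proof}
We begin with a maximum principle. Let $U$ be a $C^2$ tensor field with
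$|U|/\rho$ bounded, and let $F_0\ge0$ be a constant. We claim that
\begin{equation}\label{eq:max}
 \ip{\nabla^*\nabla U}U\le\psi|U|^2+F_0\rho|U|
 \quad\Longrightarrow\quad |U|\le c_1^{-1}F_0\rho .
\end{equation}
Where $U\ne0$, Kato's inequality gives
$\Delta|U|\ge-\psi|U|-F_0\rho$. By \eqref{eq:weight}, the function
$u=|U|/\rho$ then satisfies
\[
 \Delta u+2\ip{\nabla\log\rho}{\nabla u}\ge c_1u-F_0 .
\]
The metric is complete, its curvature is bounded, and
$|\nabla\log\rho|$ is bounded. On a component of $X$ where $\sup u>0$,
apply the Omori--Yau principle \cite{Yau} to $u^2$. It gives a sequence
of points along which $u\to\sup u$, $\nabla u\to0$ and
$\limsup\Delta u\le0$. This proves \eqref{eq:max}. The ordinary maximum
principle gives the same conclusion on a bounded domain if $U$ vanishes
on its boundary.

By \eqref{eq:weight}, a solution of $\LL h=f$ satisfies the hypothesis of
\eqref{eq:max} with $F_0=2\sup(|f|/\rho)$. The Dirichlet problem on a
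smooth bounded domain therefore has trivial kernel, and it is solvable by
the Fredholm alternative. For fixed $N$, exhaust $X$ by such domains. The
classical interior estimates give a limit $h$ with
\begin{equation}\label{eq:C0}
 \LL h=f,\qquad \|h\|_{2,\alpha}<\infty,\qquad \|h\|_0\le N^C\|f\|_0 .
\end{equation}
Uniqueness follows from \eqref{eq:max}, and invariance follows from
uniqueness.

It remains to track the dimension $D=n+N+1$ in the Schauder estimate. Let
$u\in C_c^{2,\alpha}(\RR^D)$, and let $P_s$ be the heat semigroup. Then
$\partial_i\partial_ju=-\int_0^\infty\partial_i\partial_jP_s\Delta u\,ds$.
Let $Z$ be a standard Gaussian vector. A derivative of $P_s\Delta u$ of
order $l\in\{2,3\}$ in unit directions equals
\[
 (2s)^{-l/2}\,\mathbb E\bigl[H(Z)
 \bigl(\Delta u(x+\sqrt{2s}\,Z)-\Delta u(x)\bigr)\bigr],
\]
where $H$ is a Hermite polynomial in at most three linear functions of
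$Z$, with $\mathbb EH^2\le6$. By the Cauchy--Schwarz inequality this is
at most $Cs^{-l/2}(sD)^{\alpha/2}[\Delta u]_\alpha$ in absolute value. To
compare two points $x,x'$, use $l=2$ for $s<|x-x'|^2$ and $l=3$ for
larger $s$. Integration gives
\begin{equation}\label{eq:flatschauder}
 [\partial_i\partial_ju]_\alpha\le CD^{\alpha/2}[\Delta u]_\alpha
\end{equation}
with an absolute constant $C$.

In each chart the principal part of $\LL$ is the scalar operator
$-\frac12G_*^{ij}\partial_i\partial_j$, and all its coefficients have
$C^1$ norm at most $N^C$. Multiply a component of $h$ by a radial cutoff
of radius $\sigma<\iota$ about any point of the smaller ball. Freeze the
principal coefficients at that point, make a linear change of variables,
and apply \eqref{eq:flatschauder}. The coefficients oscillate by at most
$N^C\sigma$ on the support. H\"older quotients between points at distance
at least $\sigma/2$ are controlled by suprema. Taking the supremum over
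all charts gives
\[
 \|h\|_{2,\alpha}\le N^C\bigl(\sigma\|h\|_{2,\alpha}
 +\sigma^{-3}\|h\|_2+\sigma^{-3}\|f\|_{0,\alpha}\bigr).
\]
Difference quotients of step $\theta<\iota/2$ give
$\|h\|_2\le N^C(\theta^\alpha\|h\|_{2,\alpha}+\theta^{-2}\|h\|_0)$.
Choose first $\sigma$ and then $\theta$ to be fixed negative powers of
$N$, so that the terms containing the finite number $\|h\|_{2,\alpha}$
can be absorbed. The estimate now follows from \eqref{eq:C0}.
\end{proof}

\section{Perturbation of the Ricci flow}\label{sec:perturb}

We first remove the error to any prescribed order in $\eps$. Since the
exponent in Lemma~\ref{lem:inverse} does not depend on that order, a
contraction argument then solves the gauged equation.

\begin{lemma}[Approximate solution]\label{lem:approx}
For every integer $K\ge2$ there is an admissible pair with
$\gamma|_{t=0}=g(0)$ and $a,b,e,z\in\eps^Kt^2\CC$. Its error satisfies
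$\|E\|_{0,\alpha}\le N^{C-K}$, with $C$ absolute.
\end{lemma}

\begin{proof}
Start with $(\gamma,m)=(g,\mu_0)$. Suppose that $a,b\in\eps^j\CC$ for
some $1\le j<K$. By \eqref{eq:errors}, adding $\eps^jm_j$ to $m$ changes
$b$ by $\eps^jm_j$ modulo $\eps^{j+1}\CC$, and it leaves $a$ in
$\eps^j\CC$. We may thus arrange that $b\in\eps^{j+1}\CC$. By
\eqref{eq:infinity}, the coefficient of $\eps^j$ in $a$ now vanishes at
$t=0$. It therefore equals $W^{-1}f_j$ for some $f_j\in\CC$. Use
Proposition~\ref{prop:flow} to solve
\[
 \partial_t\gamma_j+2D\Ric_g(\gamma_j)=-2f_j,\qquad \gamma_j|_{t=0}=0,
\]
and add $\eps^j\gamma_j$ to $\gamma$. By \eqref{eq:limit} this puts $a$
in $\eps^{j+1}\CC$. It changes $b$ only by an element of
$\eps^{j+1}\CC$. After $K-1$ steps, $a,b\in\eps^K\CC$.

Two further corrections, both in $\eps^K\CC$, give decay at infinity.
First subtract from $m$ the $t$-independent function
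$(1+n\eps)^{-1}b|_{t=0}$. By \eqref{eq:infinity}, $a$ and $b$ then lie in
$\eps^Kt\CC$. Next add $\eps^Kt(\widehat\gamma,\widehat m)$ to
$(\gamma,m)$, with $\widehat\gamma,\widehat m\in\CC$ independent of $t$.
In $a$ and $b$, each derivative in $t$ occurs as a smooth multiple of
$t\partial_t$, and each derivative along $M$ comes with a factor
$W^{-1}$. Consequently $(\partial_ta,\partial_tb)|_{t=0}$ changes by
$\eps^KI_\eps(\widehat\gamma,\widehat m)$, where $I_\eps$ is a pointwise
linear map with coefficients in $\CC$. Near $t=0$ we have
$p=\kappa(\gamma-t\partial_t\gamma)$, and \eqref{eq:errors} gives
\[
 I_0(\widehat\gamma,\widehat m)
 =\bigl(\kappa\widehat\gamma+\widehat m\,g(0),\ \widehat m\bigr).
\]
Hence $I_\eps$ is invertible for small $\eps$, and we can achieve
$a,b\in\eps^Kt^2\CC$. None of these steps changes $\gamma|_{t=0}$.
Lemma~\ref{lem:constraints} gives $e,z\in\eps^Kt^2\CC$.

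To estimate $E$ in the charts, write
\[
 E=bG_*+W(a-b\gamma)
 +\frac N{W\sqrt v}\bigl(z\otimes r\,dr+r\,dr\otimes z\bigr)
 +\frac{N(e-b)}{r^2w}\,(r\,dr)^2 .
\]
The form $r\,dr=y\cdot dy$ is smooth across the axis. Equation
\eqref{eq:B1} gives $e=b$ at $r=0$. Thus, for bounded $r$, the function
$(e-b)/r^2$ is smooth in $t$ and is $O(\eps^K)$ with all derivatives. In
the charts with $r_0>2$, coordinate derivatives act on $\CC$ as bounded
multiples of $\Theta$ and of derivatives along $M$, so they preserve the
factor $t^2$. This proves the bound for $E$.
\end{proof}

\begin{proposition}[Solution of the gauged equation]\label{prop:solution}
There is an admissible pair as in Lemma~\ref{lem:approx} with the
following property. For all large $N$, the equation $\FF(h)=0$ has a
smooth invariant solution such that $\|h\|_{2,\alpha}\le\eps^2$ and
$|h|\le\eps^2\rho$. For $G=G_*+h$, the curvature tensors, the Ricci
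tensors and the operators $\Ro$ of $G$ and $G_*$ differ in norm by at
most $\eps^2$, and $|\Delta_G\rho-\Delta_{G_*}\rho|\le\eps^2\rho$.
\end{proposition}

\begin{proof}
Write $\FF(h)=E+\LL h+\mathscr Q(h)$. In a chart, each component of
$\Ric(G)+\delta_G^*\beta_{G_*}h$ is a sum of at most $N^C$ monomials of
bounded degree in $G^{-1}$ and the two-jet of $h$. Their coefficients
have $C^1$ norm at most $N^C$. The tensor $S(G)$ involves in addition the
functions $\lambda,\mu$, evaluated at $r(1+\eps\tr h_F)^{1/2}$. These are
smooth with bounds independent of $N$, and they are equal constants for
small and for large $r$. Taylor's formula and the product rule for
H\"older norms therefore give
\[
 \|\mathscr Q(h)-\mathscr Q(h')\|_{0,\alpha}
 \le N^P\bigl(\|h\|_{2,\alpha}+\|h'\|_{2,\alpha}\bigr)\|h-h'\|_{2,\alpha}
\]
whenever both norms are at most $N^{-P}$. Here $P$ is an absolute
integer. Increase $P$ so that it also exceeds the exponents $C$ in
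Lemmas~\ref{lem:inverse} and~\ref{lem:approx}. We may further assume that
$|h|/\rho$, the three curvature differences, and
$|\Delta_G\rho-\Delta_{G_*}\rho|/\rho$ are at most $N^P\|h\|_{2,\alpha}$.

Now take the pair given by Lemma~\ref{lem:approx} with $K=4P+3$. Consider
the map
\[
 h\longmapsto-\LL^{-1}\bigl(E+\mathscr Q(h)\bigr)
\]
on the invariant tensors with $\|h\|_{2,\alpha}\le2N^{2P-K}$. The image
of zero has norm at most $N^{2P-K}$, and the Lipschitz constant is at
most $4N^{4P-K}=4N^{-3}$. For large $N$ the map is a contraction of this
ball. Its fixed point solves $\FF(h)=0$ and satisfies
$N^P\|h\|_{2,\alpha}\le\eps^2$. The equation is a strongly elliptic
quasilinear system with smooth coefficients at this solution, so $h$ is
smooth.
\end{proof}

\section{Removal of the gauge and proof of Theorem~\ref*{thm:main}}
\label{sec:proof}

It remains to show that the gauge term vanishes and to choose the
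profile. The corollary then follows by applying the construction to short
flows.

\begin{proposition}[Removal of the gauge]\label{prop:gauge}
For all large $N$, the metric $G=G_*+h$ of
Proposition~\ref{prop:solution} is complete and satisfies
$\Ric(G)=S(G)$.
\end{proposition}

\begin{proof}
The metric $G$ is uniformly equivalent to $G_*$, so it is complete. Its
curvature is bounded. Put $V=\beta_{G_*}h$. Then $|V|/\rho$ is bounded.
Apply $\beta_G$ to $\FF(h)=0$. By \eqref{eq:standard} and
Lemma~\ref{lem:warped},
\[
 \nabla^*\nabla V=\Ric(V)
\]
with respect to $G$. For large $N$, Lemma~\ref{lem:weight} and
Proposition~\ref{prop:solution} give
\begin{equation}\label{eq:weightG}
 \Ric(G)\le(\psi+c_1/3)G,\qquad
 \Delta_G\rho\le-(\psi+2c_1/3)\rho .
\end{equation}
The proof of \eqref{eq:max} thus applies to $G$, with $\psi+c_1/3$ and
$c_1/3$ in place of $\psi$ and $c_1$. Taking $F_0=0$ gives $V=0$, and
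\eqref{eq:gauged} reduces to \eqref{eq:modified}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First take $W=1+\kappa r^2$ with $\kappa=1/(2T)$. Then $t=T/W$ and
$\lambda=\mu=-\kappa$. Let $G_N$ be the metric of
Proposition~\ref{prop:gauge}. It satisfies (E1).

The first assertion of (E2) follows from $\gamma-g\in\eps\CC$,
$v=1+O(\eps)$ and $|h|\le\eps^2\rho$. For the second, each derivative of
$W^{-1}h$ along $M$ costs at most $C(1+r)$ relative to the chart norms.
The factor $\rho\le C(1+r)^{-4}$ absorbs two such derivatives.

For (E3), use the defining function $x=1/r$ near infinity. We have
\[
 x^2G_*=\frac\gamma q+\frac{Nq}v\,dx^2+Ng_\Sphere .
\]
This is smooth up to $x=0$, where it induces $\kappa g(0)+Ng_\Sphere$. In
fixed coordinates on the compactification, the components of $x^2h$ are
$O(x^4)$, and each derivative costs a factor $O(x^{-1})$. Thus $x^2h$
extends by zero as a $C^{2,\alpha}$ tensor. This proves (E3).

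For this profile the last term of \eqref{eq:Z} vanishes. By
Lemma~\ref{lem:weight} and Proposition~\ref{prop:solution}, the metric
$G_N$ therefore satisfies $2\ip{\Ro U}U\le(\psi+c_1/3)|U|^2$ for large
$N$ and all symmetric $U$. If $U$ has compact support, then Kato's
inequality, integration by parts and \eqref{eq:weightG} give
\[
 \int|\nabla U|^2\ge\int\bigl|\nabla|U|\bigr|^2
 \ge-\int\frac{\Delta\rho}\rho\,|U|^2\ge\int(\psi+2c_1/3)|U|^2 .
\]
This proves (E4) with $c=c_1/3$.

For the Ricci-flat metrics, fix $\tau_1<\tau_2<T$. Choose a profile that
equals $1$ for $r^2\le2\tau_2$ and then increases so quickly that
$T'=\int_0^\infty rW^{-2}dr\le T$. Apply the construction to the part of
the flow on $[T-T',T]$, translated to $[0,T']$. On $\{\tau\le\tau_2\}$
the reference metric at radius $r$ is then $g(T-\tau)$, in the original
time, and $\lambda=\mu=0$. For large $N$ we have $r_G^2<2\tau_2$ on
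$\{\tau<\tau_1\}$. The restriction $\widetilde G_N$ of $G$ to this set is
thus Ricci-flat.

On the same set $m\in\eps\CC$ and $p=\Ric(g)+O(\eps)$. Since
$b=O(\eps^2)$, formula \eqref{eq:errors} gives $m=\eps R+O(\eps^2)$.
Comparing \eqref{eq:ansatz} with \eqref{eq:perelman}, we find
\[
 \widetilde G_N-G_N^{\mathrm P}
 =(\gamma-g)+\Bigl(\frac{Nm}w-R\Bigr)d\tau^2+h,\qquad
 \frac{Nm}w-R=O(\eps).
\]
Because $d\tau^2\le C\eps G_N^{\mathrm P}$, this proves \eqref{eq:flat}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Every manifold has a metric of bounded geometry \cite{Greene,MN}. Such a
metric is the initial value of a Ricci flow of bounded geometry on a
short time interval, by Shi's theorem \cite{Shi} and the derivative
estimates in \cite[Ch.~3]{MorganTian}.

We claim that there is $N(n)$ with the following property. For every flow
of bounded geometry in dimension $n$ and every $N\ge N(n)$, a metric with
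(E1), (E3) and (E4) exists for the restriction of the flow to $[0,T]$
whenever $T$ is sufficiently small. Otherwise there are flows
$(M_j,g_j)$ and integers $N_j\to\infty$ for which this fails at
arbitrarily small times. Choose such a time $T_j$ so small that the flow
$T_j^{-1}g_j(T_jt)$, $0\le t\le1$, has injectivity radius at least one
and $|\nabla^i\Rm|\le1$ for $i\le j$. The disjoint union of these
rescaled flows has bounded geometry. Apply Theorem~\ref{thm:main} to the
union, restrict to an $M_j$ with $N_j\ge N_0$, and undo the scaling. This
is a contradiction. The claim gives (a), and it gives (b) with
$s^2=2NT$.

Finally, let $(M,g_0)$ be closed and negatively curved. For small
$\eta>0$ the flow starting from $\eta^{-1}g_0$ exists on $[0,1/2]$. Its
sectional curvatures are at most $-c_0\eta$, and
$|\nabla^j\Rm|\le C_j\eta^{1+j/2}$, with $c_0>0$ and $C_j$ independent of
$\eta$. Take $W=1+r^2$, so that $q+W^{-1}=1$. For fixed $\eta$, the
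approximate solution satisfies
\[
 p-\bigl(g+W^{-1}\Ric(g)\bigr)\in\eps\CC,\qquad
 m+1-\eps\bigl(n+W^{-1}R\bigr)\in\eps^2\CC .
\]
Take $\eta$ small and then $N$ large. Formulas \eqref{eq:A} and
\eqref{eq:Pi} give
\[
 A\le-\tfrac\eps2\bar G,\qquad \eps m\le-\tfrac\eps2,\qquad
 \Pi\le-\tfrac\eps2\gamma .
\]
By the Gauss equation, planes tangent to $M$ have curvature at most
\[
 -\frac{c_0\eta}{2W}-\frac{\eps q}2\le-\frac{c_0\eta}{4W}-\frac\eps2 .
\]
By the Codazzi equation, the components of $\bar R$ with exactly one
normal index have norm at most $C\eta^{3/2}\sqrt{\eps/W}+o(\eps)$, with
$C$ independent of $\eta$. A decomposable bivector on $B$ has the form
$\omega+\nu\wedge Y$, with $\omega\in\Lambda^2TM$ decomposable. Its cross
term is at most
\[
 \frac{c_0\eta}{4W}|\omega|^2+C\eta^2\eps|Y|^2
 +o(\eps)\bigl(|\omega|^2+|Y|^2\bigr).
\]
Hence $\bar G$ has sectional curvature at most $-\eps/4$. The
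$\Lambda^2TB$ component of a decomposable bivector on $X$ is again
decomposable, so Lemma~\ref{lem:warped} gives the same bound for $G_*$.
By Proposition~\ref{prop:solution}, the curvature of $G_N$ differs from
that of $G_*$ by at most $\eps^2$. Thus $G_N$ is negatively curved.
\end{proof}

\end{document}
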